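# Univalent universes without spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unit type, dependent sums and dependent products make a universe into a polynomial pseudomonad and pseudoalgebra. In a topos, the corresponding operations on the subobject classifier suffice to construct all finite colimits. We prove that the analogous statement for univalent universes is false. We construct a natural model of Martin-Löf type theory with a hierarchy of univalent universes, propositional resizing, excluded middle and choice, in which no universe contains a $d$-sphere for any $d\geq 2$. Higher inductive types therefore cannot in general be constructed from these axioms. We also obtain a complete, locally cartesian closed $\infty$-category with a subobject classifier, a natural numbers object and enough univalent universes, which does not have pushouts.

**Contents**

1. Review of natural models
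2. Review of hypercompleteness
3. Thickened spaces and bounded maps
4. Univalent type theory need not have spheres
5. Acknowledgements

## 1. Review of natural models

This section recalls known material and formulates the question we answer. We work in ZFC with arbitrarily large inaccessible cardinals.

**Definition 1.1** ([Awo18]). A **natural model** is a category $\mathbb C$ with a terminal object, together with a representable map of presheaves $p:\dot{\mathcal U}\to\mathcal U$. The elements of $\mathcal U$ and $\dot{\mathcal U}$ are its types and terms.

Awodey and Newstead regard $p$ as a polynomial, with extension $P_p$, and describe the basic type formers algebraically.

**Theorem 1.2** ([AN18, Theorem 4.1]). *A natural model supports a unit type and dependent sums exactly when $p$ carries a polynomial pseudomonad structure, given by cartesian morphisms $\eta:i_1\Rightarrow p$ and $\mu:p\cdot p\Rightarrow p$. It also supports dependent products exactly when $p$ carries a pseudoalgebra structure $\zeta:P_p(p)\Rightarrow p$.*

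**Remark 1.3.** Suppose that a subpresheaf $\mathcal U'\subseteq\mathcal U$ contains the unit type and is closed under $\Sigma$ and $\Pi$. The restriction of $p$ to $\mathcal U'$ is representable, and the pullback squares $\eta,\mu,\zeta$ restrict to it. So it is again a pseudomonad and a pseudoalgebra. The same holds for a subobject of a universe.

**Definition 1.4.** Let $\mathsf T$ be intensional Martin-Löf type theory with $1$, $\Sigma$, $\Pi$, identity types, $0$, $+$, $\mathbb N$, function extensionality, and univalent Tarski universes $U_0,U_1,\dots$. Each universe is closed under these type formers, is included in the next, and has a code in the next.

We also consider three axioms from [UFP13, Chapter 3].

- *Propositional resizing:* every proposition is equivalent to one in $U_0$.
- *Excluded middle:* $A+\neg A$ for every proposition $A$.
- *Choice:* $\prod_{a:A}\|B(a)\|\to\|\prod_{a:A}B(a)\|$ for every set $A$ and family of sets $B$.

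**Definition 1.5.** For a universe $U$ and $d\geq1$, the type of **$d$-spheres in $U$** is

$$\mathsf{Sph}^d(U)=\sum_{S:U}\ \sum_{s:S}\ \sum_{\ell:\Omega^d(S,s)}\ \prod_{X:U}\mathsf{isEquiv}\Big(\mathrm{ev}_{s,\ell}:(S\to X)\to\sum_{x:X}\Omega^d(X,x)\Big).$$

This asks for less than the usual higher inductive type. There are no judgemental computation rules, and $S$ need only map into types of its own universe. Two inhabitants are related by a unique structure-preserving equivalence, so $\mathsf{Sph}^d(U)$ is a proposition by univalence. If $U$ has pushouts, then iterated suspensions of $1+1$ inhabit it [UFP13, §6.5].

The prototype for Theorem 1.2 is the subobject classifier $\top:1\to\Omega$ of a topos, an analogy developed in [Awo25]. There, $\bot$, $\vee$ and $\exists$ can be defined from $\Rightarrow$ and $\forall$. By the theorem of Mikkelsen and Paré [Par74], all finite colimits then exist. Homotopy type theory instead postulates its colimits, as higher inductive types, and Shulman's definition of an elementary $\infty$-topos [Shu17] includes finite colimits as an axiom.

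**Question 1.6.** Do the pseudomonad and pseudoalgebra of Theorem 1.2, together with identity types, natural numbers, univalent universes and a subobject classifier, already yield pushouts? Do they at least yield the $2$-sphere?

Several colimits are known to be constructible. Resizing gives propositional truncations and set quotients [UFP13]. Frey and Rasekh [FR23] construct finite coproducts in every locally cartesian closed $\infty$-category with a subobject classifier. Bezem, Buchholtz, Grayson and Shulman [BBGS21] construct the circle from univalence and propositional truncation, and Wärn [Wär23] constructs Eilenberg–Mac Lane spaces. Awodey, Frey and Speight [AFS18] encode certain higher inductive types using an impredicative universe.

In the other direction, the $\pi$-finite spaces studied by Anel [Ane21] lack pushouts. They also lack natural numbers and enough universes closed under the type formers, so they do not model $\mathsf T$. To our knowledge, both parts of Question 1.6 have remained open.

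We answer both in the negative. In Section 2 we exhibit an $\infty$-topos in which the spheres $S^d$, $d\geq 2$, are not hypercomplete. In Section 3 we use it to build a transfinite increasing chain of $\infty$-toposes. The inclusions preserve $1$, $\Sigma$, $\Pi$, identity types and $\Omega$, while the spheres change at every step. In Section 4 we pass to the union of the chain, which retains the former structure and has no such spheres.

## 2. Review of hypercompleteness

We use $\infty$-toposes in the sense of [Lur09]. The material below is standard, except that Proposition 2.4 adapts a known example to the spaces we need.

Write $\mathcal S$ for the $\infty$-category of spaces. For an $\infty$-topos $\mathcal G$, write $\Delta:\mathcal S\to\mathcal G$ for the constant sheaf functor and $\Gamma$ for its right adjoint.

A map is **$\infty$-connected** if it is $n$-connected for every $n$. Such maps are stable under pullback. An object is **hypercomplete** if it is local with respect to them. The hypercomplete objects include the truncated objects, are closed under limits, and form an $\infty$-topos $\mathcal G^\wedge$. The reflection $X\mapsto X^\wedge$ is accessible and left exact, and inverts precisely the $\infty$-connected maps [Lur09, §6.5.2].

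A class of maps is **local** if it is stable under pullback and small coproducts, and contains every map whose pullback along an effective epimorphism it contains [Lur09, 6.2.3.14]. A local class with only a set of members over each object, up to equivalence, has a **classifier** $\dot U\to U$ [Lur09, 6.1.6.3]. This means that pullback identifies $\mathrm{Map}(X,U)$ with the space of members of the class over $X$. Classifiers are the same as univalent families [GK17].

**Definition 2.1.** A pullback-stable class of maps is **closed** if it contains all monomorphisms and the map $\mathbb N\to1$, and is closed under composition, diagonals, and dependent products $f_*g$ of composable members.

If $f\circ g$ and $f$ belong to a closed class, then so does $g$. Indeed, $g$ is a composite of a pullback of the diagonal of $f$ and a pullback of $f\circ g$.

We call a map **$\kappa$-small** if it is relatively $\kappa$-compact, meaning that its pullback over any $\kappa$-compact object has $\kappa$-compact domain. In $\mathcal S$, for inaccessible $\kappa$, this says that its fibres are essentially $\kappa$-small.

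**Lemma 2.2.** *Let $\mathcal G$ be an $\infty$-topos. The following hold for every sufficiently large inaccessible $\kappa$.*

(a) *In each of $\mathcal S$, $\mathcal G$ and $\mathcal G^\wedge$, the $\kappa$-small maps form a closed local class with a classifier.*

(b) *The functors $\Delta$, $\Gamma$, $(-)^\wedge$ and $\mathcal G^\wedge\hookrightarrow\mathcal G$ preserve $\kappa$-small maps.*

*Proof.* For (a), see [Lur09, §6.1.6] and, for dependent products, [LM21].

For (b), take $\kappa$ so large that the $\kappa$-compact objects of the three categories generate under colimits, are closed under finite limits, and are preserved by the four accessible functors. Every map between $\kappa$-compact objects is then $\kappa$-small. Let $q^*\dashv q_*$ be either adjunction, and let $Y\to X$ be $\kappa$-small in the relevant category.

For $q^*$, cover $X$ by $\kappa$-compact objects $D$. The pullback of $q^*Y$ to $q^*D$ is the $\kappa$-compact object $q^*(D\times_XY)$, and locality applies.

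For $q_*$, the pullback of $q_*Y$ along a map $D\to q_*X$ is

$$D\times_{q_*q^*D}q_*(q^*D\times_XY),$$

which is $\kappa$-compact whenever $D$ is. ∎

**Definition 2.3.** Let $\mathcal O$ be the category of transitive $\mathbb Z$-sets $\mathbb Z/n$, for $n\geq1$, with equivariant maps. Give it the topology in which every nonempty sieve covers. From now on, $\mathcal G$ denotes the $\infty$-topos of sheaves on $\mathcal O$.

A presheaf $F$ is a sheaf exactly when

$$F(\mathbb Z/m)\longrightarrow F(\mathbb Z/n)^{hH},\qquad H=m\mathbb Z/n\mathbb Z,\tag{2.1}$$

is an equivalence whenever $m\mid n$. The $0$-truncated objects of $\mathcal G$ are the continuous $\widehat{\mathbb Z}$-sets.

The **stalk** of $F$ is $\operatorname{colim}_nF(\mathbb Z/n)$, taken along the canonical projections. The stalk functor is a point of $\mathcal G$ which is conservative on $0$-truncated objects, so it detects effective epimorphisms. Applying this to iterated diagonals shows that a map which is an equivalence on stalks is $\infty$-connected.

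We use Miller's theorem [Mil84]: if $H$ is a finite group and $K$ is a finite-dimensional CW complex, then $K\to\mathrm{Map}(BH,K)$ is an equivalence. The next argument follows Wieland's example in [Lur09, 7.2.2.31], which treats finite complexes whose homotopy groups are all $p$-torsion.

**Proposition 2.4.** *Let $K$ be a connected finite CW complex such that $\pi_r(K)$ has an element of prime order $p$ for some $r\geq3$. Then $\Delta K$ is not hypercomplete in $\mathcal G$.*

*Proof.* Let $Y=\mathrm{Map}_*(S^2\cup_pe^3,K)$. This is a finite limit of copies of $K$ and the point. Since $\Delta$ is left exact, it suffices to show that $\Delta Y$ is not hypercomplete.

The space $Y$ is a loop space, so its components are all equivalent. For $i\geq1$ there is an exact sequence

$$0\to\pi_{i+3}(K)/p\to\pi_i(Y)\to\pi_{i+2}(K)[p]\to0.$$

Hence these groups $\pi_i(Y)$ are torsion, and $\pi_{r-2}(Y)\neq0$.

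The conclusion of Miller's theorem passes to limits, so $Y\simeq\mathrm{Map}(BH,Y)$ for every finite group $H$. By (2.1), the constant presheaf with value $Y$ is already a sheaf. It is therefore $\Delta Y$.

Define a second presheaf by

$$F(\mathbb Z/n)=\mathrm{Map}\big((\mathbb Z/n)_{h\mathbb Z},Y\big)=\mathrm{Map}(\mathbb R/n\mathbb Z,Y).$$

It satisfies (2.1), because $H$ acts freely on $\mathbb R/n\mathbb Z$ with quotient $\mathbb R/m\mathbb Z$. Replacing $Y$ by its Postnikov truncations expresses $F$ as a limit of truncated sheaves. So $F$ is hypercomplete.

The constant loops give a map $j:\Delta Y\to F$. Evaluation at $0$ gives retractions $F(\mathbb Z/n)\to Y$ compatible with the canonical projections. Their fibres are loop spaces of $Y$, on which the transition from $m$ to $n$ is the $(n/m)$-th power map. As the homotopy groups are torsion, the colimit of these fibres is contractible. Thus $j$ is an equivalence on stalks, and so is $\infty$-connected.

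If $\Delta Y$ were hypercomplete, then $j$ would be an equivalence. Evaluating at $\mathbb Z/1$ would give $Y\simeq\mathrm{Map}(S^1,Y)$ by constant loops, and hence $\Omega Y\simeq1$. This contradicts $\pi_{r-2}(Y)\neq0$. ∎

**Example 2.5.** The proposition applies to every $S^d$ with $d\geq2$, since $\pi_4(S^2)=\mathbb Z/2$, and $\pi_{d+1}(S^d)=\mathbb Z/2$ for $d\geq3$.

More generally, it applies to every connected, noncontractible finite complex with finite fundamental group. The universal cover of such a complex is finite and noncontractible, so it has nonzero reduced mod $p$ homology for some $p$. By [MN84], a simply connected finite complex with this property has $p$-torsion in infinitely many homotopy groups.

## 3. Thickened spaces and bounded maps

### 3.1 A chain of $\infty$-toposes

Define $R:\mathcal S\to\mathcal G$ by $RB=(\Delta B)^\wedge$. This functor is left exact, and for hypercomplete $H$ we have

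$$\mathrm{Map}(RB,H)\simeq\mathrm{Map}(B,\Gamma H).\tag{3.1}$$

**Definition 3.1.** Let $\lambda$ be an ordinal. A **$\lambda$-thickened space** $X$ consists of a space $|X|$ and, for each $\beta<\lambda$, an $\infty$-connected map $X_\beta\to R|X|$ in $\mathcal G$.

A map $f:Y\to X$ consists of a map $|f|:|Y|\to|X|$ and maps $f_\beta:Y_\beta\to X_\beta$ over $R|f|$. We call $|f|$ and the $f_\beta$ the **coordinates** of $f$. We write $\mathcal E_\lambda$ for the resulting full subcategory of the comma $\infty$-category.

**Lemma 3.2.**

(a) *$\mathcal E_\lambda$ is an $\infty$-topos. Its colimits and finite limits are computed coordinatewise.*

(b) *For $\alpha\leq\lambda$, the restriction $L_\alpha:\mathcal E_\lambda\to\mathcal E_\alpha$ is left exact. It has a fully faithful right adjoint, which sets $X_\beta=R|X|$ for $\beta\geq\alpha$.*

*Proof.* An $\infty$-connected map $X_\beta\to R|X|$ is the same as an equivalence $X_\beta^\wedge\simeq R|X|$. Therefore

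$$\mathcal E_\lambda\simeq\mathcal S\times_{(\mathcal G^\wedge)^\lambda}\mathcal G^\lambda.$$

This is a limit of $\infty$-toposes along inverse image functors, so (a) follows from [Lur09, 6.3.2.3].

For (b), left exactness follows from (a). If $X_\beta=R|X|$, then the space of maps $T_\beta\to X_\beta$ over a given $R|T|\to R|X|$ is contractible. This gives the adjunction, and its counit is an equivalence. ∎

We regard $\mathcal E_\alpha$ as a full subcategory of $\mathcal E_\lambda$, obtaining a chain

$$\mathcal S=\mathcal E_0\subseteq\mathcal E_1\subseteq\cdots\subseteq\mathcal E_\omega\subseteq\cdots.$$

Each inclusion has a left exact reflector, so it preserves limits and dependent products.

**Definition 3.3.** The **comparison maps** of $f:Y\to X$ in $\mathcal E_\lambda$ are

$$c_\beta(f):Y_\beta\longrightarrow R|Y|\times_{R|X|}X_\beta.$$

The **support** of $f$ is the set of $\beta$ for which $c_\beta(f)$ is not an equivalence. The support of an object $X$ is that of $X\to1$.

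Thus $\mathcal E_\alpha$ consists of the objects whose support is contained in $\alpha$.

**Lemma 3.4.** *Let $f:Y\to X$ be a map in $\mathcal E_\lambda$.*

(a) *Pulling back $f$ does not enlarge its support. Pulling back along an effective epimorphism leaves the support unchanged. The support of a coproduct of maps is the union of their supports.*

(b) *The support of $f$ is contained in $\alpha$ exactly when the unit square exhibits $f$ as a pullback of $L_\alpha f$. Pullback along $X\to L_\alpha X$ identifies $(\mathcal E_\alpha)_{/L_\alpha X}$ with the category of such maps over $X$.*

(c) *If $f$ is $n$-truncated for some $n$, then its support is empty.*

*Proof.* (a) Since $R$ is left exact, the comparison map of the pullback of $f$ along $X'\to X$ is the pullback of $c_\beta(f)$ along $X'_\beta\to X_\beta$. The coordinate functors preserve coproducts and effective epimorphisms, and being an equivalence is a local property.

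(b) The unit square is automatically cartesian on underlying spaces and in the coordinates $\beta<\alpha$. In a coordinate $\beta\geq\alpha$, it is cartesian exactly when $c_\beta(f)$ is an equivalence. The second assertion follows from the left exactness of $L_\alpha$.

(c) Hypercompletion inverts $c_\beta(f)$, so this map is $\infty$-connected. It is also $n$-truncated, being a map between $n$-truncated objects over $X_\beta$. Hence it is an equivalence. ∎

By (b) and (c), the $n$-truncated objects over $X$ are the same as the $n$-truncated spaces over $|X|$. We record what this says about subobjects.

**Lemma 3.5.** *The following hold in $\mathcal E_\lambda$.*

(a) *The subobjects of $X$ correspond to the subsets of $\pi_0|X|$. They are all complemented, and $1+1$ is a subobject classifier.*

(b) *A map $f$ is an effective epimorphism exactly when $\pi_0|f|$ is surjective.*

(c) *$X$ is the coproduct of its **components** $X^c$, the subobjects corresponding to the elements $c\in\pi_0|X|$.*

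*Proof.* For a set $I$, the sheaf $\Delta I$ is truncated, so $RI=\Delta I$. Hence $I\in\mathcal E_0$ is the coproduct of $I$ copies of $1$ in $\mathcal E_\lambda$.

Part (a) now follows from Lemma 3.4(b,c). Part (b) follows because a map is an effective epimorphism exactly when it factors through no proper subobject. For (c), pull back the coproduct decomposition of $\pi_0|X|$ along $X\to\pi_0|X|$. ∎

### 3.2 Bounded maps

Fix an inaccessible $\kappa$ as in Lemma 2.2, and let $\lambda\geq\kappa$. In this subsection, *small* means $\kappa$-small. The lower bound on $\kappa$ depends only on $\mathcal G$, and not on $\lambda$. This allows us to use $\kappa$ to bound both sizes and supports.

**Definition 3.6.** A map $f:Y\to X$ in $\mathcal E_\lambda$ is **$\kappa$-bounded** if

1. all its coordinates are small; and
2. for each component $X^c$, the restriction of $f$ over $X^c$ has support contained in some ordinal $\alpha_c<\kappa$.

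An object $X$ is $\kappa$-bounded if $X\to1$ is.

Since $R$ preserves small maps, this notion is unchanged when $\lambda$ is increased. The main point is closure under dependent products, which are not computed coordinatewise.

**Lemma 3.7.** *Let $\alpha<\kappa$, and let $Z\xrightarrow{g}Y\xrightarrow{f}X$ be maps in $\mathcal E_\alpha$ with small coordinates. Then the dependent product $f_*g:W\to X$ has small coordinates.*

*Proof.* We construct $W$ explicitly. Let $P\to|X|$ be the dependent product of $|g|$ along $|f|$ in $\mathcal S$. For $\beta<\alpha$, put

$$P_\beta=RP\times_{R|X|}X_\beta.$$

Applying $R$ to the evaluation map $P\times_{|X|}|Y|\to|Z|$ yields a map

$$P_\beta\times_{X_\beta}Y_\beta\longrightarrow R|Z|\times_{R|Y|}Y_\beta.$$

Pull back $c_\beta(g)$ along this map, and take the dependent product along $P_\beta\times_{X_\beta}Y_\beta\to P_\beta$. Call the result $N_\beta\to P_\beta$.

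Let $T\to X$ be a map in $\mathcal E_\alpha$. By Definition 3.1 and the universal properties just used, a map $T\times_XY\to Z$ over $Y$ amounts to the following data:

> $(*)$ a map $|T|\to P$ over $|X|$ and, for each $\beta<\alpha$, a lift to $N_\beta$ of the induced map $T_\beta\to P_\beta$.

The maps $N_\beta\to RP$ need not be $\infty$-connected, so a further step is needed to represent these data by a thickened space. The projection $P_\beta\to RP$ is $\infty$-connected. Hence $P_\beta^\wedge\simeq RP$, and we have a factorisation

$$N_\beta\longrightarrow N_\beta^\wedge\times_{RP}P_\beta\longrightarrow P_\beta.\tag{3.2}$$

Let $|W|\to P$ be the product, in $\mathcal S_{/P}$, of the objects

$$P\times_{\Gamma RP}\Gamma(N_\beta^\wedge),\qquad\beta<\alpha.$$

By (3.1) there are maps $R|W|\to N_\beta^\wedge$ over $RP$. Put

$$W_\beta=R|W|\times_{N_\beta^\wedge}N_\beta.$$

The projection $W_\beta\to R|W|$ is a pullback of $N_\beta\to N_\beta^\wedge$, so it is $\infty$-connected. Thus $W$ is an object of $\mathcal E_\alpha$ over $X$.

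A map $T\to W$ over $X$ consists of a map $|T|\to P$ over $|X|$ and, for each $\beta<\alpha$,

- a lift of $R|T|\to RP$ to $N_\beta^\wedge$; and
- a lift to $N_\beta$ of the resulting map $T_\beta\to N_\beta^\wedge\times_{RP}P_\beta$.

The objects $N_\beta^\wedge$ and $RP$ are hypercomplete, and $T_\beta\to R|T|$ is $\infty$-connected. So the first item is the same as a lift of $T_\beta\to P_\beta$ through the second map of (3.2). The two items together are therefore a lift of $T_\beta\to P_\beta$ to $N_\beta$. We have recovered $(*)$, naturally in $T$, so $W$ is the dependent product.

It remains to check sizes, using Lemma 2.2. The maps $P\to|X|$ and $P_\beta\to X_\beta$ are small. The map $c_\beta(g)$ is a map between small objects over $Y_\beta$, so it is small. Hence $N_\beta\to P_\beta$ is small, as are $N_\beta^\wedge\to RP$ and its image under $\Gamma$.

The fibres of $|W|\to P$ are thus products of fewer than $\kappa$ small spaces. As $\kappa$ is inaccessible, $|W|\to P$ is small, and so is $|W|\to|X|$.

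Finally, $W_\beta\to N_\beta$ is a pullback of $R|W|\to N_\beta^\wedge$, which is a map between small objects over $RP$. So the composite $W_\beta\to N_\beta\to P_\beta\to X_\beta$ is small. ∎

**Theorem 3.8.** *The $\kappa$-bounded maps form a closed local class in $\mathcal E_\lambda$. This class contains every truncated map $f$ for which $|f|$ is small. It has a classifier $u_\kappa:\dot U_\kappa\to U_\kappa$ which lies in $\mathcal E_\kappa$ and does not depend on $\lambda\geq\kappa$.*

*Proof.* *Locality.* Condition 1 of Definition 3.6 is local because it is so in each coordinate. Condition 2 is stable under coproducts by its form. It is stable under pullback along $X'\to X$ by Lemma 3.4(a), since each component of $X'$ maps into a single component of $X$.

Suppose that $X'\to X$ is an effective epimorphism. By Lemma 3.5(b), every component of $X$ receives an effective epimorphism from a component of $X'$. So condition 2 descends, again by Lemma 3.4(a).

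*Truncated maps.* A truncated map $f$ has empty support, so each $f_\beta$ is a pullback of $R|f|$. It is therefore $\kappa$-bounded if $|f|$ is small. This covers all monomorphisms and $\mathbb N\to1$.

*Composition, diagonals and dependent products.* Let $Z\xrightarrow{g}Y\xrightarrow{f}X$ be $\kappa$-bounded. All three constructions commute with pullback in $X$, so by locality we may assume that $|X|$ is connected. Then $Y$ has fewer than $\kappa$ components. Since $\kappa$ is regular, the supports of $f$ and $g$ are contained in a single $\alpha<\kappa$.

By Lemma 3.4(b), both maps are pulled back from $\mathcal E_\alpha$, so we may assume that they lie there. The three constructions then stay in $\mathcal E_\alpha$, which gives condition 2. Condition 1 holds coordinatewise for composites and diagonals, and by Lemma 3.7 for dependent products.

*The classifier.* By condition 1 there is only a set of $\kappa$-bounded maps over a given object, up to equivalence. So the class has a classifier $u_\kappa$ in $\mathcal E_\kappa$.

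Now let $X\in\mathcal E_\lambda$. Every $\kappa$-bounded map has support contained in $\kappa$. By Lemma 3.4(b), the $\kappa$-bounded maps over $X$ correspond to those over $L_\kappa X$. They are therefore classified by

$$\mathrm{Map}(L_\kappa X,U_\kappa)\simeq\mathrm{Map}(X,U_\kappa).\qquad∎$$

The next lemma shows that this universe has no spheres, even when the universal property is tested only against its own members.

**Lemma 3.9.** *Let $K$ be as in Proposition 2.4. There is no $\kappa$-bounded object $S$ with a map $K\to\mathrm{Map}(1,S)$ such that*

$$\mathrm{Map}(S,X)\longrightarrow\mathrm{Map}\big(K,\mathrm{Map}(1,X)\big)$$

*is an equivalence for every $\kappa$-bounded object $X$.*

*Proof.* Suppose that $S$ is such an object. Since $1$ has a single component, $S$ lies in $\mathcal E_\alpha$ for some $\alpha<\kappa$.

Let $K'$ be the colimit in $\mathcal E_{\alpha+1}$ of the constant $K$-indexed diagram with value $1$. By Lemma 3.2(a), we have $|K'|=K$ and $K'_\beta=\Delta K$ for $\beta\leq\alpha$. Since $\alpha+1<\kappa$, the object $K'$ is $\kappa$-bounded.

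Both $S$ and $K'$ belong to the category of $\kappa$-bounded objects of $\mathcal E_{\alpha+1}$, and they corepresent the same functor on it. Hence $S\simeq K'$. But $S_\alpha=R|S|$ is hypercomplete, whereas $K'_\alpha=\Delta K$ is not, by Proposition 2.4. ∎

## 4. Univalent type theory need not have spheres

We can now answer Question 1.6, first for $\infty$-categories and then for natural models. Let

$$\mathcal B=\bigcup_{\lambda}\mathcal E_\lambda,$$

where the union is over all ordinals.

**Theorem 4.1.**

(a) *The $\infty$-category $\mathcal B$ is locally small, complete and locally cartesian closed. It has a subobject classifier and a natural numbers object.*

(b) *Every map of $\mathcal B$ is a pullback of a univalent family which classifies a closed class.*

(c) *A small diagram $D$ in $\mathcal B$ has a colimit if and only if $\operatorname{colim}R|D|$, computed in $\mathcal G$, is hypercomplete.*

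(d) *The span $1\leftarrow S^1\to1$ has no pushout in $\mathcal B$.*

*Proof.* (a) Every small diagram lies in some $\mathcal E_\lambda$. The inclusions are fully faithful and preserve limits and dependent products. By Lemma 3.5 and its proof, the sets $2$ and $\mathbb N$ are a subobject classifier and a natural numbers object in every $\mathcal E_\lambda$.

(b) A given map is $\kappa$-bounded for all sufficiently large inaccessible $\kappa$. Apply Theorem 3.8.

(c) Suppose that $D$ lies in $\mathcal E_\alpha$. For $\lambda>\alpha$, its colimit in $\mathcal E_\lambda$ has coordinate $\operatorname{colim}R|D|$ at each $\beta$ with $\alpha\leq\beta<\lambda$. If this sheaf is hypercomplete, then these colimits lie in $\mathcal E_\alpha$. They all agree, and give a colimit in $\mathcal B$.

Conversely, let $C$ be a colimit in $\mathcal B$, and enlarge $\alpha$ so that $C\in\mathcal E_\alpha$. Then $C$ is also the colimit in the full subcategory $\mathcal E_{\alpha+1}$. Hence $\operatorname{colim}R|D|\simeq C_\alpha=R|C|$ is hypercomplete.

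(d) The circle is truncated, so $RS^1=\Delta S^1$. The colimit in (c) is therefore $\Delta S^2$, which is not hypercomplete by Example 2.5. ∎

So the theorem of Mikkelsen and Paré fails for elementary $\infty$-toposes, and pushouts cannot be omitted from the definition in [Shu17]. Definitions that do not postulate colimits, such as that of [Pet26], do not imply their existence.

To obtain a strict model we use the following theorem of Shulman.

**Theorem 4.2** ([Shu19, §11 and Appendix A]). *Every $\infty$-topos is presented by a left exact localisation of an injective model category of simplicial presheaves which gives a natural model of $\mathsf T$. Its types are presented by fibrations, and $\Sigma$, identity types and $\Pi$ present composition, diagonals and dependent products. The universes may be chosen large enough to classify any given set of maps. The model also has W-types, pushouts and truncations.*

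**Theorem 4.3.** *There is a natural model of $\mathsf T$ with the following properties.*

(a) *Propositional resizing, excluded middle and choice hold.*

(b) *Every type is equivalent to one in some $U_i$. Up to equivalence, each $U_i$ contains the circle and is closed under W-types, set quotients, $n$-truncations and $n$-truncated pushouts.*

(c) *For every $i$ and every $d\geq2$, the type $\neg\,\mathsf{Sph}^d(U_i)$ is inhabited.*

*Proof.* Choose inaccessibles $\kappa_0<\kappa_1<\cdots$ as in Lemma 2.2, such that the object $U_{\kappa_i}$ is $\kappa_{i+1}$-bounded. This can be done successively, because $U_{\kappa_i}$ does not depend on $\lambda$. Put $\lambda=\sup_i\kappa_i$. Apply Theorem 4.2 to $\mathcal E_\lambda$, with universes $V_0,V_1,\dots$ so large that $V_0$ classifies every $u_{\kappa_i}$. Call this the ambient model.

*The universes.* By univalence, the classifying map $U_{\kappa_i}\to V_i$ is a monomorphism in $\mathcal E_\lambda$. Represent it by the simplicial subpresheaf of $V_i$ consisting, at each object of the site, of the path components in its image.

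This inclusion has unique lifts against objectwise acyclic cofibrations, so it is an injective fibration. Its domain and codomain are local objects, so it is a fibration in the localised model structure. It thus gives a small family of propositions $Q_i(A)$, for $A:V_i$, whose terms are strictly unique. Define

$$U_i=\sum_{A:V_i}Q_i(A),$$

with decoding inherited from $V_i$. This is a univalent universe classifying the $\kappa_i$-bounded maps.

Apply Theorem 3.8 to the generic pair of types over $\sum_{A:U_i}(A\to U_i)$. It shows that the codes for $\Sigma$ and $\Pi$ in $V_i$ restrict to $U_i$. The same theorem treats $1$, identity types, $0$ and $\mathbb N$. For binary sums, factor $A+B\to X$ as $A+B\to X+X\to X$. The first map is a coproduct of bounded maps, and the second is truncated with finite fibres.

The inclusion of $V_i$ in $V_{i+1}$ restricts to one of $U_i$ in $U_{i+1}$. The code for $U_i$ lies in $U_{i+1}$ by the choice of $\kappa_{i+1}$. Equations between codes are inherited, since $U_i\to V_i$ is a strict monomorphism.

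*The natural model.* Restrict the presheaf of types of the ambient model to those types which are $\kappa_i$-bounded for some $i$. This subpresheaf contains the universes $U_i$ and their decodings, and is closed under the type formers of $\mathsf T$. By Remark 1.3 it inherits the pseudomonad and pseudoalgebra. The remaining introduction, elimination and computation rules restrict as well. We have a natural model of $\mathsf T$.

*Proof of* (a). Every monomorphism is $\kappa_0$-bounded, which gives resizing. Every monomorphism is complemented, which gives excluded middle.

For choice, let $Z\xrightarrow{g}Y\xrightarrow{f}X$ be $0$-truncated maps with $g$ an effective epimorphism. We must show that $f_*g$ is an effective epimorphism. By Lemma 3.4(b,c), it is the pullback of the dependent product $|f|_*|g|$ in $\mathcal E_0=\mathcal S$. The latter has nonempty fibres by the axiom of choice for sets, and Lemma 3.5(b) applies.

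*Proof of* (b). The first assertion holds by construction. Form the circle, a set quotient, an $n$-truncation or an $n$-truncated pushout in the ambient model, starting from $\kappa_i$-bounded data. The result is a truncated map. Its underlying map of spaces is given by the same construction in $\mathcal S$, since $|-|$ is an inverse image functor. That map is $\kappa_i$-small, so Theorem 3.8 applies.

The M-type of a family in $U_i$ is built from $\mathbb N$, $\Sigma$, $\Pi$ and identity types [ACS15], so it lies in $U_i$. The canonical map $j$ from the ambient W-type to this M-type is an embedding. Indeed, its fibre over $j(\sup(a,t))$ is the product of its fibres over the elements $j(t(b))$, and so is contractible by induction. Hence the W-type is $\kappa_i$-bounded.

*Proof of* (c). The type $\mathsf{Sph}^d(U_i)$ is a closed proposition. By Lemma 3.5(a), it is equivalent to $0$ or to $1$. Suppose it is $1$, so that it has a global element $(S,s,\ell,\dots)$.

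Then $S$ is a $\kappa_i$-bounded object. The type $\sum_{x:X}\Omega^d(X,x)$ presents the cotensor $X^{S^d}$, so $(s,\ell)$ is a map $S^d\to\mathrm{Map}(1,S)$. Taking global elements in Definition 1.5 shows that

$$\mathrm{Map}(S,X)\longrightarrow\mathrm{Map}\big(S^d,\mathrm{Map}(1,X)\big)$$

is an equivalence for every $\kappa_i$-bounded $X$. This contradicts Lemma 3.9. Hence $\mathsf{Sph}^d(U_i)$ is equivalent to $0$. ∎

**Corollary 4.4.** *For every $i$ and every $d\geq2$, the proposition $\mathsf{Sph}^d(U_i)$ is independent of $\mathsf T$ with propositional resizing, excluded middle and choice. In particular, this theory cannot construct the $2$-sphere, suspensions or pushouts in any of its universes.*

*Proof.* The proposition holds, together with the three axioms, in the model that Theorem 4.2 provides for $\mathcal S$. Its negation holds in the model of Theorem 4.3. Suspensions or pushouts in $U_i$ would inhabit $\mathsf{Sph}^2(U_i)$. ∎

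**Remark 4.5.** Together with [BBGS21], this settles the constructibility of every sphere: $S^d$ can be constructed exactly when $d\leq1$. The obstruction is not confined to spheres. By Lemma 3.9 and Example 2.5, it applies to every connected, noncontractible finite complex with finite fundamental group.

| Structure | In the universes of Theorem 4.3 |
|---|---|
| Pseudomonad ($1$, $\Sigma$) and pseudoalgebra ($\Pi$) | present |
| Identity types, $\mathbb N$, W-types, subobject classifier | present |
| Finite coproducts, set quotients, truncations, $S^1$ | present |
| $S^d$ and $\mathbb{RP}^d$ for $d\geq2$, and $\mathbb{CP}^d$ for $d\geq1$ | absent |
| Arbitrary suspensions and pushouts | absent |

**Remark 4.6.** The result has two limitations. First, the model contains noncontractible $\infty$-connected types, so it does not decide what can be constructed under Whitehead's principle. Second, it does not exclude a type in a larger universe which has the mapping property of a sphere only with respect to a smaller universe. The sphere of $\mathcal E_{\kappa_i}$ is such a type: it lies in $U_{i+1}$ and has the mapping property for $U_i$, but not for $U_{i+1}$.

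## 5. Acknowledgements

The algebraic description of universes that motivates Question 1.6 is due to Awodey and Newstead [AN18]. The idea of comparing a constant sheaf with a sheaf of free loop spaces by means of Miller's theorem is Wieland's, as reported by Lurie [Lur09]. Proposition 2.4 adds only the passage to a mapping space out of a Moore space, and treats all primes at once.

That the local types for a left exact localisation form a model with its own universes is developed by Rijke, Shulman and Spitters [RSS20]. The first step in Lemma 3.7 is the usual formula for dependent products in an Artin gluing. The strict ambient model is Shulman's [Shu19]. The chain of thickened spaces, the universes of bounded maps and the resulting independence theorems are, to our knowledge, new.

## References

[ACS15] B. Ahrens, P. Capriotti and R. Spadotti. Non-wellfounded trees in homotopy type theory. *TLCA*, 2015.

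[AFS18] S. Awodey, J. Frey and S. Speight. Impredicative encodings of (higher) inductive types. *LICS*, 2018.

[AN18] S. Awodey and C. Newstead. Polynomial pseudomonads and dependent type theory. arXiv:1802.00997.

[Ane21] M. Anel. The category of $\pi$-finite spaces. arXiv:2107.02082.

[Awo18] S. Awodey. Natural models of homotopy type theory. *Math. Structures Comput. Sci.* 28, 2018.

[Awo25] S. Awodey. Algebraic type theory, Part 1: Martin-Löf algebras. arXiv:2505.10761.

[BBGS21] M. Bezem, U. Buchholtz, D. Grayson and M. Shulman. Construction of the circle in UniMath. *J. Pure Appl. Algebra* 225, 2021.

[FR23] J. Frey and N. Rasekh. Constructing coproducts in locally Cartesian closed $\infty$-categories. *Homology Homotopy Appl.* 25, 2023.

[GK17] D. Gepner and J. Kock. Univalence in locally cartesian closed $\infty$-categories. *Forum Math.* 29, 2017.

[LM21] G. Lo Monaco. Dependent products and 1-inaccessible universes. *Theory Appl. Categ.* 37, 2021.

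[Lur09] J. Lurie. *Higher Topos Theory*. Princeton University Press, 2009.

[Mil84] H. Miller. The Sullivan conjecture on maps from classifying spaces. *Ann. of Math.* 120, 1984; correction, 121, 1985.

[MN84] C. McGibbon and J. Neisendorfer. On the homotopy groups of a finite dimensional space. *Comment. Math. Helv.* 59, 1984.

[Par74] R. Paré. Colimits in topoi. *Bull. Amer. Math. Soc.* 80, 1974.

[Pet26] M. Petrowitsch. Homotopy type theory as the internal language of elementary $\infty$-toposes. arXiv:2612.10708.

[RSS20] E. Rijke, M. Shulman and B. Spitters. Modalities in homotopy type theory. *Log. Methods Comput. Sci.* 16, 2020.

[Shu17] M. Shulman. Elementary $(\infty,1)$-topoi. *The n-Category Café*, 2017.

[Shu19] M. Shulman. All $(\infty,1)$-toposes have strict univalent universes. arXiv:1904.07004.

[UFP13] The Univalent Foundations Program. *Homotopy Type Theory: Univalent Foundations of Mathematics*. Institute for Advanced Study, 2013.

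[Wär23] D. Wärn. Eilenberg–MacLane spaces and stabilisation in homotopy type theory. *J. Homotopy Relat. Struct.* 18, 2023.
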